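# Two affine Cantor sets whose sum is a Cantor set of positive measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Palis asked whether the arithmetic sum of two affine Cantor sets must either have Lebesgue measure zero or contain an interval. We show that it need not, even for homogeneous Cantor sets. The proof combines a borderline thickness argument with a new $L^2$ estimate for convolutions of Cantor measures at prescribed scalings.

## 1. Introduction

An *affine Cantor set* is the attractor of finitely many (at least two) affine contractions of $\mathbb R$ that send its convex hull to disjoint intervals. It is *homogeneous* if the maps have the same linear part. Motivated by homoclinic bifurcations, Palis [P] (see also [PT]) asked whether the sum, or equivalently the difference, of two dynamically defined Cantor sets always, or at least generically, has measure zero or contains an interval. He asked this both for smooth and for affine Cantor sets.

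**Previous results.** In the smooth class both questions are settled. Moreira and Yoccoz [MY] proved the generic statement. Sannami [Sa] disproved the universal one; see also [BPV]. Sannami's example has been quoted as affine, but it is a $C^\infty$ Cantor set with varying ratios of dissection. There are also counterexamples among random Cantor sets [MSS].

For affine sets with incommensurable logarithmic ratios, the sum has the expected dimension [PS]. When the dimensions add up to more than one, the sum generically has positive measure [GN], and small perturbations with additional freedom create an interval [T]. The convolution of the natural measures can nevertheless be singular for a residual set of scalings [NPS]. The recent absolute continuity theorem for prescribed convolutions in [ARW] requires one factor to be nonlinear. None of these results decides whether the dichotomy holds for every affine pair. We prove that it does not.

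**Theorem 1.** *There are homogeneous affine Cantor sets $A,B$, with ratios $15^{-a}$ and $10^{-a}$ for some integer $a$, such that every open interval in $(0,\infty)$ contains uncountably many $t$ for which $A+tB$ is a Cantor set of positive Lebesgue measure.*

The generic affine conjecture is a separate problem, which remains open (see [GLW]). Our main analytic estimate also gives the following.

**Theorem 2.** *These sets carry fully supported self-similar measures $\mu,\nu$ such that, for independent $U\sim\mu$ and $V\sim\nu$, the variable $U+tV$ has an $L^2$ density for every rational $t>0$.*

**Method.** Mihailescu [Mi] uses Newhouse thickness [N] to force overlaps of Cantor sets, producing points with several prehistories alongside points with only one. We push this idea to the borderline of the thickness inequality. Thickness forces $A+B-B$ to cover $\mathbb R/\mathbb Z$, but one point is covered only by extremal codings. Write $N=15^a$ and $M=10^a$. Replacing $B-B$ by $(M^j-1)B$ ties the two codings together and forbids the extremal pairs. This opens a gap, at a cost in measure that tends to zero as $j\to\infty$.

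At $t=(M^j-1)M^lN^{-K}$, this gap recurs in $A+tB$ with period $N^{-K}$. Resonant scalings of this kind were used in [NPS]. The main difficulty is to show that almost no further measure is lost at these special parameters, where almost-everywhere projection theorems say nothing. Sections 2 and 3 provide the necessary estimate. Lemma 3 adapts Stewart's argument on digits in two bases [St].

The only deep result we use is the following special case of [Ba, Theorem 1].

**Baker's theorem.** *There is an absolute constant $C$ with the following property. Let $\gamma>0$ be rational, with numerator and denominator at most $\mathcal H$, where $\mathcal H\ge4$. Let $b_1,b_2$ be integers of modulus at most $\mathcal B$, and let $0<\sigma<1/2$. If $\Lambda=b_1\log15+b_2\log10+\log\gamma$ is nonzero, then $|\Lambda|\ge\sigma^{C\log\mathcal H}e^{-\sigma\mathcal B}$.*

Throughout, $L=100$, $e(x)=e^{2\pi ix}$, $\widehat\mu(\xi)=\int e(-\xi x)\,d\mu(x)$, and $\|x\|=\operatorname{dist}(x,\mathbb Z)$.

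## 2. Counting resonances

In this section the positive constants $c,C,C_0,C_1$ are absolute. In particular, they do not depend on $a$ or $t$.

Fix $t>0$. For integers $0\le j<j'$, call $s\in\mathbb Z$ *resonant on $[j,j']$* if there are integers $i$ and $1\le p,q\le N^{4L^j}$ with
$$|\log(tN^sM^{-i}p/q)|\le N^{-L^{j'}/2}.$$
This property passes to subintervals of $[j,j']$.

Put $j_0=0$. Let $j_{m+1}$ be the least $j>j_m$, if one exists, such that $s$ is not resonant on $[j_m,j]$. Set
$$\Gamma(s)=\{j_1,j_2,\dots\},\qquad k(s,J)=k_t(s,J)=\#(\Gamma(s)\cap[1,J]).$$
Two facts follow directly.

- If $(j,j']$ misses $\Gamma(s)$, then $s$ is resonant on $[j,j']$.
- If $s$ is resonant on $[j,j']$, then $k(s,j')\le j+1$.

For $s\ne s'$, put $h(s,s')=\lceil\log_L|s-s'|\rceil$.

**Lemma 3.** *If $h=h(s,s')$ and $0\le u\le v\le h$ are integers, then*
$$1+\#\big((\Gamma(s)\cup\Gamma(s'))\cap(u,v]\big)\ge \frac{c(v-u)}{\log(2+h-u)}.$$

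*Proof.* Suppose both $s$ and $s'$ are resonant on $[j,j']$, where $j\le h-2$. Put $\Delta=s-s'$, so that $|\Delta|>100L^j$. Subtracting the two resonance relations gives
$$\Lambda=a\Delta\log15+ai\log10+\log\gamma,\qquad |\Lambda|\le2N^{-L^{j'}/2}.$$
Here $\gamma$ has numerator and denominator at most $N^{8L^j}$, and consequently $|i|\le C|\Delta|$. Since $3^{a|\Delta|}>N^{8L^j}$, the $3$-adic valuation shows that $\Lambda\ne0$.

Apply Baker's theorem with $\sigma=L^j/|\Delta|$. It gives $aL^{j'}\le CaL^j\log(|\Delta|/L^j)$. Hence
$$j'-j\le C\log(2+h-j).$$

Now let $n$ be the cardinality in the statement. The integers $u,\dots,v-1$ split into at most $n+1$ runs $[j,j']$ such that $(j,j']$ misses $\Gamma(s)\cup\Gamma(s')$. By the preceding bound, each run has at most $1+C\log(2+h-u)$ elements. ∎

**Lemma 4.** *An interval of length $L^J$ contains at most $C_0^{k+1}$ integers $s$ with $k(s,J)\le k$.*

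*Proof.* Any two such integers have $h\le J$. Lemma 3 applied to $(0,h]$ gives $2k+1\ge ch/\log(2+h)$.

Fix an absolute power of two $d_0$ such that $cd/\log(2+d)-1\ge2\sqrt d$ for all $d\ge d_0$. Choose a power of two $d_1\ge d_0$, with $d_1\le C(k+1)^2$, that exceeds all these values of $h$.

Consider the binary tree of dyadic intervals $[md,(m+1)d)\subset[0,d_1)$ with $d\ge d_0$. Call such an interval *crowded for $s$* if either $m=0$, or $\Gamma(s)\cap[1,J]$ has at least $\sqrt d$ points in $[(m-1)d,(m+1)d)$. At most $1+2k/\sqrt d$ intervals of length $d$ are crowded.

Let $\mathcal T(s)$ consist of the crowded intervals all of whose ancestors are crowded. It is a rooted subtree with at most $C(k+1)$ vertices. There are therefore at most $C^{k+1}$ possibilities for $\mathcal T(s)$.

Suppose $s\ne s'$ have the same tree, and let $h=h(s,s')$. A dyadic interval of length $d$ containing $h$ is crowded for at least one of $s,s'$. Indeed, either $m=0$, or $h\ge d$ and Lemma 3 applies to $(h-d,h]$. Descending from the root, we see that every such interval belongs to the common tree.

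Thus, among integers with a given tree, $h$ takes at most $Cd_0(k+1)$ values. A set of integers on whose pairs $h$ takes $m$ values has at most $L^m$ elements. To see this, cut its convex hull into $L$ equal parts, in each of which the largest value of $h$ no longer occurs, and use induction. The lemma follows. ∎

Take $C_0\ge1$ and fix $\delta=1/(2C_0)$. For every interval $\mathcal I$ of length $L^J$ and every real $k_0$, Lemma 4 gives
$$\sum_{s\in\mathcal I,\ k(s,J)\ge k_0}\delta^{k(s,J)}\le 2C_0\,2^{-k_0}.\tag{1}$$
For $x\ge1$, let $J(x)=\max(0,\lfloor\log_L(x/2)\rfloor)$. Define
$$S(r,n)=\sum_{n<s\le r}\delta^{k(s,J(s-n))}.$$

**Lemma 5.** *For all integers $r$ and $R\ge1$, there is an integer $n$ with $R\le r-n\le2R$ and $S(r,n)\le C_1$.*

*Proof.* Let $J$ be large. By Lemma 3, two integers with $k(\cdot,J)\le\sqrt J$ cannot satisfy $J\le h\le2J$. So within an interval of length $L^{2J}$, all such integers lie in an interval of length $L^J$. Applying (1) to these integers and to the others separately gives
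$$\sum_{r-2R<s\le r}\delta^{k(s,J)}\le C\big(1+RL^{-J}2^{-\sqrt J}\big).$$
For bounded $J$, this follows directly from (1).

At most $2L^{J+1}$ positive integers $x$ have $J(x)=J$. Hence
$$\sum_{R\le r-n\le 2R}S(r,n)\le C\sum_{J\le J(2R)}\big(L^J+R\,2^{-\sqrt J}\big)\le CR.\qquad∎$$

For $s\ge1$, put
$$\kappa_t(s)=k_t(s,J(s)),\qquad \Sigma(t)=\sum_{s\ge1}\delta^{\kappa_t(s)}.$$
By (1),
$$\sum_{s\ge R,\ \kappa_t(s)\ge J(s)^{1/4}}\delta^{\kappa_t(s)}\le C\sum_{J\ge J(R)}2^{-J^{1/4}},\tag{2}$$
and the right side tends to zero as $R\to\infty$. Since $J(s)\le h(s,0)\le J(s)+2$, Lemma 3 also gives
$$\kappa_t(s)\ge\frac{cJ'}{\log(4+J(s))}-1-k_t(0,J')\qquad(0\le J'\le J(s)).\tag{3}$$

**Corollary 6.** *The series $\Sigma(t)$ converges uniformly on any set of parameters on which $\sup_Jk_t(0,J)$ is bounded. In particular, it converges for each rational $t>0$, and it converges uniformly for $t=1-M^{-j}$, $j\ge1$.*

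*Proof.* The first statement follows from (2) and (3). If $t$ is rational, then $0$ is resonant on every $[i,i']$ with $i$ large enough.

For $t=1-M^{-j}$, the integer $0$ is resonant on $[0,i]$ when $1\le i\le\log_Lj$, by approximating $t$ by $1$. It is resonant on every $[i,i']$ with $i\ge\log_Lj$, by using the fraction $t$ itself. So $k_t(0,J)\le1$. ∎

## 3. The $L^2$ estimate

Fix an absolute $\varepsilon\in(0,1/3)$ so small that $\gamma_0=\exp(C_1\sqrt{3\varepsilon})-1$ satisfies
$$(\varepsilon+\gamma_0)(1+\gamma_0)\le\delta^2.\tag{4}$$

Let $\mu$ and $\nu$ be laws of numbers in $[0,1]$ with independent, identically distributed digits in bases $N$ and $M$ respectively. Let $\varphi,\psi$ be the Fourier transforms of the digit distributions. Then
$$\widehat\mu(\xi)=\prod_{i\ge1}\varphi(\xi/N^i),\qquad\widehat\nu(\xi)=\prod_{i\ge1}\psi(\xi/M^i).$$
Assume that $N\ge10/\varepsilon$ and that the following hold.

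**(F1)** $\displaystyle\sum_{0<|m|<N/2}\ \sup_{|x-m|\le1/2}|\varphi(x/N)|^{3/2}|\varphi(x)|^{1/2}\le\varepsilon$.

**(F2)** If $|\psi(x)|^2>\varepsilon/2$ and $|\psi(Mx)|^2>\varepsilon/2$, then $\|x\|<1/(2M)$.

Fix $t\ge1/2$. Put $w_t(\xi)=|\widehat\mu(\xi)\widehat\nu(t\xi)|^2$ and $\lambda_i=M^i/t$.

### A weighted tree

A *node of level $n\ge0$* is an interval $I=N^{n+1}[m-\frac12,m+\frac12)$ with $m\in\mathbb Z$. Nodes of level zero are *leaves*. Since $N$ is odd, each node of level $n+1$ splits into $N$ children of level $n$. One of them, the *central child*, has the same centre as its parent.

Give $I$ the weight
$$\omega(I)=\Big(\sup_{|x-m|\le1/2}|\varphi(x/N)|^{3/2}|\varphi(x)|^{1/2}\Big)\prod_{i:\ N^{n+3}<\lambda_i\le N^{n+4}}\ \sup_{\xi\in I}|\psi(\xi/\lambda_i)|^2.$$
These weights have the following properties.

- They lie in $[0,1]$, and nodes containing $0$ have weight $1$.
- By (F1) and periodicity, the noncentral children of any node have total weight at most $\varepsilon$.
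- On a leaf, $w_t$ is at most the product of the weights of that leaf and all its ancestors. This follows by taking $x=\xi/N^{n+1}$ at level $n$.

The *chain weight* from $I$ to a descendant $I'$ is the product of the weights along the path between them, including $I'$ and excluding $I$. Let $m(I,n)$ be the sum of the chain weights from $I$ to its descendants of level $n$.

For $s>n\ge0$, define
$$P(s,n)=\sup_I\sum_{I'\ne I''}\omega(I')m(I',n)\,\omega(I'')m(I'',n).$$
Here $I$ ranges over nodes of level $s$, and the sum is over ordered pairs of distinct children of $I$. Put
$$G(r,n)=\sum_{n<s\le r}\sqrt{P(s,n)}.$$

If $m_1\ge m_2\ge\dots\ge0$, then $(\sum_{i\ge2}m_i)^2\le\sum_{i\ne i'}m_im_{i'}$. Start at a node $I$ of level $r$, and repeatedly move to a child $I'$ maximizing $\omega(I')m(I',n)$. Stop at a node $I^*$ of level $R$, where $n\le R\le r$. The weight discarded in the step from level $s$ is at most $\sqrt{P(s,n)}$. Thus the level-$n$ descendants of $I$ outside $I^*$ have total chain weight at most
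$$\sum_{R<s\le r}\sqrt{P(s,n)}.\tag{5}$$
Taking $R=n$ gives
$$m(I,n)\le(\text{largest chain weight from $I$ to level }n)+G(r,n).\tag{6}$$

**Lemma 7.** *Let $0\le j<j'$, $u=2L^j$ and $v=L^{j'}\le s$. Suppose two distinct nodes of level $s-u$ lie in the same node of level $s$. If each has a descending chain to level $s-v$ in which all the weights exceed $\varepsilon$, then $s$ is resonant on $[j,j']$.*

*Proof.* Each chain uses only central children, so its nodes have a common centre $\xi$. Let $i_0\le i\le i_1$ be the indices with $N^{s-v+3}<\lambda_i\le N^{s-u+3}$.

The function $|\psi|^2$ is $2\pi M$-Lipschitz. Hence each factor $\sup_I|\psi(\cdot/\lambda_i)|^2$ differs from its value at $\xi$ by at most $\pi/N<\varepsilon/2$. It follows that $|\psi(\xi/\lambda_i)|^2>\varepsilon/2$ for $i_0\le i\le i_1$.

By (F2), $\|\xi/\lambda_{i-1}\|=M\|\xi/\lambda_i\|$ for $i_0<i\le i_1$. Therefore
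$$\operatorname{dist}(\xi,\lambda_{i_1}\mathbb Z)\le\lambda_{i_0}/2\le N^{s-v+4}/2.$$

The two centres differ by $pN^{s-u+1}$, where $1\le p<N^u$. So for some integer $q$,
$$\left|1-\frac{q\lambda_{i_1}}{pN^{s-u+1}}\right|\le N^{u-v+3}\le N^{-0.9v}.$$
Since $\lambda_{i_1}>N^{s-u+2}$, we have $1\le q\le p$. The fraction $p/(qN^{u-1})$, with exponent $i_1$, now witnesses the resonance. ∎

**Proposition 8.** *For $s>n\ge0$,*
$$P(s,n)\le3\varepsilon\,\delta^{2k(s,J(s-n))}\big(1+G(s-1,n)\big)^2,\tag{7}$$
$$1+G(s,n)\le\exp\big(\sqrt{3\varepsilon}\,S(s,n)\big).\tag{8}$$

*Proof.* We use induction on $s$, for all $n$ simultaneously. Inequality (7) implies
$$1+G(s,n)\le\big(1+G(s-1,n)\big)\big(1+\sqrt{3\varepsilon}\,\delta^{k(s,J(s-n))}\big).$$
As $G(n,n)=0$, it suffices to prove (7), assuming (8) for smaller $s$.

Let $k=k(s,J(s-n))$, let $j_1<\dots<j_k$ be the first elements of $\Gamma(s)$, and put $j_0=0$ and $n_0=s-1$. For $1\le i\le k$, Lemma 5 gives $n_i$ with
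$$L^{j_i}\le s-n_i\le2L^{j_i},\qquad S(s,n_i)\le C_1.$$
Then $n_0>n_1>\dots>n_k\ge n$. By induction,
$$G(n_{i-1},n_i)\le G(s-1,n_i)\le\gamma_0.$$

Follow pairs of chains that separate immediately below a fixed node of level $s$. At level $n_0$, the sum of the products of their chain weights is at most $2\varepsilon+\varepsilon^2\le3\varepsilon$.

Suppose such a pair has reached nodes $I',I''$ of level $n_{i-1}$. We have $s-n_{i-1}\le2L^{j_{i-1}}$ and $s-n_i\ge L^{j_i}$, and $s$ is not resonant on $[j_{i-1},j_i]$. By Lemma 7, at least one of $I',I''$ has all its chain weights to level $n_i$ at most $\varepsilon$. Thus (6) and (4) give
$$m(I',n_i)\,m(I'',n_i)\le(\varepsilon+\gamma_0)(1+\gamma_0)\le\delta^2.$$

Each of these $k$ passages therefore multiplies the total by at most $\delta^2$. By (6), the remaining passage from $n_k$ to $n$ multiplies it by at most $(1+G(s-1,n))^2$. This proves (7). ∎

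Let $I_s$ be the node of level $s$ containing $0$. Its central child has weight $1$, and $m(I_{s-1},0)\ge1$. Pairing this child with the other children gives
$$\sum_{\text{leaves }I\subset I_s\setminus I_{s-1}}\sup_Iw_t\ \le\ P(s,0)\ \le\ \delta^{2\kappa_t(s)}e^{2\Sigma(t)}.\tag{9}$$
Consequently, if $\Sigma(t)<\infty$, then $U+tV$ has a density $f_t\in L^2$, with norm bounded in terms of $N$ and $\Sigma(t)$. By Corollary 6, this holds for every rational $t\ge1/2$.

## 4. The Cantor sets

**Proposition 9.** *There are an integer $a$ with $N\ge10/\varepsilon$, digit sets $\mathcal D_A\subset\{0,\dots,N-2\}$ and $\mathcal D_B\subset\{0,\dots,M-2\}$, and strictly positive probability vectors on them, for which (F1) and (F2) hold. Moreover, with $A=\operatorname{supp}\mu$ and $B=\operatorname{supp}\nu$:*

**(F3)** *$\psi$ vanishes on $5^{-a}\mathbb Z\setminus\mathbb Z$, and $\mathcal D_A$ meets every residue class modulo $3^a$.*

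**(G1)** *$A+B-B+\mathbb Z=\mathbb R$.*

**(G2)** *There is a point $z_*$ outside $A+(M^j-1)B+\mathbb Z$ for every $j\ge1$.*

The convex hulls of $A$ and $B$ have length less than one, so their first-level pieces have disjoint hulls. Both sets are thus homogeneous affine Cantor sets.

*Proof.* We choose a large integer $H$ first, and $a$ last.

**A finite pattern.** Take $x_1,\dots,x_H$ independently and uniformly in $(0,1)$, and put $x_0=0$. With probability tending to one as $H\to\infty$:

1. The number $0$ and the differences $x_i-x_{i'}$, $i\ne i'$, are pairwise more than $H^{-5}$ apart modulo one.
2. $|\sum_{i=1}^He(mx_i)|<H^{3/4}$ for all integers $0<|m|\le H^{21}$.
3. $x^*:=\max x_i>1/2$.

The first assertion is a union bound over $O(H^4)$ nonzero integer linear forms. The second follows from Hoeffding's inequality. These conditions are open, so we may satisfy them with all $x_i\in\mathbb Z[1/5]$.

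Choose $D\in\mathbb Z[1/5]\cap[H^{-8},2H^{-8}]$, and put $X=\{0,D,x_1,\dots,x_H\}$. Distinct elements of $X-X$ are at least $D$ apart modulo one. Choose $y_0\in\mathbb Z[1/5]$ so that the set $Y$ of fractional parts of $y_0+X-X$ lies in $[2D,1-2D]$.

Next choose integers $b$ and $v_0$ such that $7^{-b}\le H^{-20}$ and
$$\beta=v_03^{-b}+7^{-b}\quad\text{satisfies}\quad\ell:=\beta-x^*\in[H^{-20},2H^{-20}].$$
Then $1/2<\beta<1$. Put
$$\alpha=1-2\cdot7^{-b},\qquad\tau=\frac{D-2\ell}{2\ell}.$$
For large $H$ we have $\tau D\ge2$.

Take $a$ large with $M\equiv1\pmod{21^b}$ and $N\equiv1\pmod{7^b}$. Then $MX$, $NX$ and $NY$ consist of integers, and
$$(M-1)\beta\in\mathbb Z,\qquad(N-1)\alpha\in\mathbb Z,\qquad-2N\ell\equiv\alpha\pmod1.\tag{10}$$

**The set $B$.** The number $b_0=M\ell-\beta=(M-1)\beta-Mx^*$ is an integer. Put
$$\mathcal D_B=MX+\{0,\dots,b_0\}.$$
The hull of $B$ is $[0,\beta]$. The digits associated with $x\in X$ give a part of $B$ with hull $[x,x+\ell]$. Give each residue class modulo $5^a$ total probability $5^{-a}$, divided equally among its digits.

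**The set $A$.** For $y\in Y$, put $O_y=(y-2\ell,y)$. Let $\mathcal D_A$ consist of the integers $0\le d\le(N-1)\alpha$ for which $N^{-1}[d,d+\alpha]$ misses every $O_y$. Use equal probabilities.

The hull of $A$ is $[0,\alpha]$. By (10), both endpoints of each $O_y$ are endpoints of first-level pieces, so $O_y$ is exactly a gap of $A$. For large $a$, the set $\mathcal D_A$ contains $0,\dots,3^a-1$. Thus (F3) holds.

**Proof of (F1).** The set $\mathcal D_A$ is obtained from $\{0,\dots,N-1\}$ by deleting $R=O(H^2)$ runs, each of length at most $3\ell N$. Summing geometric series gives, for $1/2\le|x|\le N/2$,
$$|\varphi(x/N)|\le C\Big(\frac{|\sin\pi x|}{|x|}+R\min(\ell,|x|^{-1})\Big),\qquad|\varphi(x)\sin\pi x|\le \frac{CR}N.$$
Together with $|\varphi|\le1$, these bound the sum in (F1) by $C(R/N)^{1/2}+CR^{3/2}\ell^{1/2}$. This is less than $\varepsilon$ when $H$, and then $a$, are large.

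**Proof of (F2).** Let $\varrho$ be normalized Lebesgue measure on $X+[0,\ell]$. For large $H$, we have $|\widehat\varrho(m)|^2<\varepsilon/4$ at every nonzero integer $m$. For $|m|\le H^{21}$ this follows from condition 2, and for larger $|m|$ from $|\widehat\varrho(m)|\le1/(|m|\ell)$.

Fix $H$ and let $a\to\infty$. Since $b_0/5^a\to\infty$, the digit distribution of $\nu$ differs from the uniform distribution on $\mathcal D_B$ by $o(1)$ in total variation. Hence, uniformly in $x$,
$$|\psi(x)|\le\frac1{2b_0\|x\|}+o(1).$$
The hypotheses of (F2) therefore imply $\|x\|,\|Mx\|\le C'/M$, with $C'$ independent of $a$.

Take $|x|\le1/2$. Then $|Mx-m|\le C'/M$ for an integer $m$ with $|m|\le C'+1$. Comparison with Riemann sums gives $\psi(x)=\widehat\varrho(m)+o(1)$. This forces $m=0$, and so $|x|\le C'/M^2<1/(2M)$.

**Thickness.** Put $\widetilde A=A+\mathbb Z$. We claim that any two distinct gaps of $\widetilde A$ satisfy
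$$\operatorname{dist}(O,O')\ge\tau\min(|O|,|O'|).\tag{11}$$
Let $\mathcal O$ consist of the integer translates of $(\alpha,1)$ and of the intervals $O_y$. Its members have lengths at most $2\ell$ and mutual distances at least $D-2\ell$.

At stage $r$ of the construction of $\widetilde A$, the hulls of the pieces have the form $N^{-r}[m,m+\alpha]$. Passing to stage $r+1$ creates gaps of the forms $N^{-r}(O_y+m)$ and $N^{-r-1}((\alpha,1)+m)$. Assign these the generations $r$ and $r+1$ respectively. The initial gaps have generation zero.

Suppose $O$ has generation $r$ and $O'$ has generation at most $r$. If $O'$ has generation $r$, it belongs to $N^{-r}\mathcal O$. Otherwise it is already a gap at stage $r$, so it begins and ends with a member of $N^{-r}\mathcal O$. In both cases,
$$\operatorname{dist}(O,O')\ge(D-2\ell)N^{-r}\ge\tau|O|.$$
This proves (11).

**Proof of (G1).** The symmetric set $B-B$ is self-similar with overlaps. Its digits are $\mathcal D_B-\mathcal D_B$ and its hull is $[-\beta,\beta]$. Since $2\beta>1$, the hulls of its first-level pieces have union
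$$\Pi=X-X+[-\ell,\ell].$$

Suppose $z+B-B$ misses $\widetilde A$. By compactness, the hull of every piece of sufficiently high level lies in a gap of $\widetilde A$. We show that if this holds for all children of a piece, then it holds for the piece itself.

The union of the children's hulls is a copy of $\Pi$, scaled by some $\sigma>0$, that misses $\widetilde A$. Consider its two intervals corresponding to the centres $x^*$ and $x^*-D$. They are closed, have length $2\ell\sigma$, and are at distance $2\ell\sigma\tau$. By (11), they lie in the same gap, whose length exceeds $D\sigma$.

The same applies to the centres $-x^*$ and $-x^*+D$. The two gaps so obtained are at distance less than $2\sigma\le\tau D\sigma$. By (11) they coincide, and this gap contains the hull of the parent piece.

Going up to level zero, we find an interval of length $2\beta>1$ that misses $\widetilde A$. This is impossible, and (G1) follows.

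**Proof of (G2).** Put $z_*=y_0-\ell$. Let $v\in B$, and let $v'\in B$ be obtained by deleting its first $j$ digits. Then $(M^j-1)v\equiv v'-v\pmod1$. Choose $x,x'\in X$ with $v\in[x,x+\ell]$ and $v'\in[x',x'+\ell]$.

The point $z_*+v-v'$ lies in some $O_y+\mathbb Z$ unless $(v,v')=(x,x'+\ell)$ or $(v,v')=(x+\ell,x')$. If $v=x$, all digits after the first are zero, so $v'=0\ne x'+\ell$. If $v=x+\ell$, all digits after the first are maximal, so $v'=\beta\notin X$. Neither exception can occur. Hence $z_*-(M^j-1)v\notin\widetilde A$. ∎

From now on $a,A,B,\mu,\nu$ are fixed, and constants may depend on them.

## 5. The gaps cost arbitrarily little measure

Let $g_j$ be the density of $U+(M^j-1)V$ on $\mathbb R/\mathbb Z$. It exists by Section 3.

**Lemma 10.** *We have $|\{g_j>0\}|\to1$ as $j\to\infty$.*

*Proof.* Let $V'$ be an independent copy of $V$. Since $U+V'$ has a density, so does $U+V'-V$. Call this density $F$. We first show that $F>0$ almost everywhere on $A+B-B$.

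For $n\ge1$, choose $i$ such that $t=N^nM^{-i}\in[1,M)$. Then $k_t(s,J)=k_1(s+n,J)$, and so
$$\Sigma(t)=\sum_{s>n}\delta^{k_1(s,J(s-n))}.$$
By Lemma 5, for every $R$ there is $n\in[R,2R]$ for which the terms with $s\le3R$ sum to at most $C_1$. For $s>3R$ we have $J(s-n)\ge J(s)-1$. Hence $\Sigma(t)\le C_1+\Sigma(1)/\delta$. By (9), $\|f_t\|_2\le C$ for infinitely many $n$.

Fix $z\in A+B-B$ and a representation $z=u+v'-v$. For such an $n$, condition on the first $n$ digits of $U$ being those of $u$, and on the first $i$ digits of $V',V$ being those of $v',v$. This event has positive probability. The conditional law of $U+V'-V$ is a translate of the law of $N^{-n}(U+tV'-tV)$.

The density of $U+tV'-tV$ has $L^2$ norm at most $C$. By Cauchy–Schwarz, it is positive on a set of measure at least $C^{-2}$. Thus $\{F>0\}$ has measure at least $C^{-2}N^{-n}$ within distance $(1+2M)N^{-n}$ of $z$.

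So $\{F>0\}$ has positive upper density at every point of $A+B-B$, and Lebesgue's density theorem proves the claim. By (G1), the periodization $g_\infty$ of $F$ is positive almost everywhere on $\mathbb R/\mathbb Z$.

Put $t_j=1-M^{-j}$. For each integer $m$,
$$\widehat g_j(m)=\widehat\mu(m)\,\widehat\nu(t_jm)\prod_{i=1}^j\psi(-m/M^i)\ \longrightarrow\ \widehat\mu(m)\widehat\nu(m)\widehat\nu(-m)=\widehat g_\infty(m).$$
Also $|\widehat g_j(m)|^2\le w_{t_j}(m)$. By Corollary 6 and (9), the tails of $\sum_m|\widehat g_j(m)|^2$ are small uniformly in $j$. Hence $g_j\to g_\infty$ in $L^2$, which proves the lemma. ∎

## 6. Moving to a resonant parameter

For rational $t>1/2$, put
$$\mathcal M(t)=|\{f_t>0\}|,\qquad\text{so that}\qquad0<\mathcal M(t)\le|A+tB|.$$
In this section, fix a rational $t_0>1/2$ and $q=M^{j_*}-1$ with $j_*\ge1$. Constants may depend on both.

**Lemma 11.** *There is a sequence of integers $K\to\infty$, with integers $l=l(K)$, such that $t_K=qM^lN^{-K}\to t_0$, $\sup_K\Sigma(t_K)<\infty$, and*
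$$\eta(R):=\sup_K\sum_{s\ge R,\ |s-K|\ge R}\delta^{\kappa_{t_K}(s)}\longrightarrow0\qquad(R\to\infty).\tag{12}$$

*Proof.* Let $J_1$ be large. Let $Q$ be a much larger denominator of a continued fraction convergent of the irrational number $\log_MN$. Any arc of length $\lambda$ in $\mathbb R/\mathbb Z$ contains $\lambda Q+O(1)$ of the points $\log_Mq-K\log_MN$, $Q\le K<2Q$.

We claim that $K\in[Q,2Q)$ and $l$ can be chosen so that:

(i) $|\log(t_K/t_0)|\le N^{-L^{J_1}}$.

(ii) Whenever $J_1^2<J(s)<(\log\log Q)^{3/2}$ and $\sqrt{J(s)}\le j\le2\sqrt{J(s)}$, the integer $s$ is not resonant on $[j,j+1]$ for $t_K$.

Each pair $(s,j)$ in (ii) excludes at most $N^{8L^j}$ arcs of values of $\log_Mt_K$ modulo one, each of length at most $N^{-50L^j}$. Their total length is at most
$$\sum_{j>J_1}2L^{j^2+1}N^{-42L^j}=o\big(N^{-L^{J_1}}\big).$$
Their total number is $Q^{o(1)}$, because $j\le2(\log\log Q)^{3/4}$. So at least $cQN^{-L^{J_1}}-Q^{o(1)}$ values of $K$ satisfy both conditions. This is positive for large $Q$. Letting $J_1\to\infty$ produces our sequence.

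We next show that $\kappa_{t_K}(s)\ge J^{1/4}$ whenever $s<K/2$ and $J=J(s)$ exceeds a constant independent of $K$. There are three cases.

- Suppose $J\le J_1^2$. By (i) and the rationality of $t_0$, we have $k_{t_K}(0,J_1)\le C$. Apply (3) with $J'=\min(J,J_1)\ge\sqrt J$.
- Suppose $J_1^2<J<(\log\log Q)^{3/2}$. For every $j$ in (ii), we have $j+1\in\Gamma(s)$. Thus $\kappa_{t_K}(s)\ge\sqrt J-1$.
- Suppose $J\ge(\log\log Q)^{3/2}$. Since $t_KN^KM^{-l}=q$, we have $k_{t_K}(K,\cdot)\le C$. Also $J\le h(s,K)\le C\log Q$. Lemma 3 gives $\kappa_{t_K}(s)\ge cJ/\log\log Q-C\ge cJ^{1/3}-C$.

By (2), the terms with $s<K/2$ have uniformly small tails.

Finally, let $s\ge K/2$ with $h=h(s,K)\ge2$. Since $|s-K|\le s$, we have $h-2\le J(s)$. Lemma 3, applied to $s$ and $K$, gives
$$\kappa_{t_K}(s)\ge k_{t_K}(s,h-2)\ge\frac{ch}{\log(2+h)}-C.$$
The integers $s$ with a given $h$ lie in an interval of length $2L^h$. By (1), they contribute at most $C2^{-ch/\log(2+h)}$, which is summable in $h$. This proves (12). That sum omits at most $3R$ terms of $\Sigma(t_K)$, so $\Sigma(t_K)$ is bounded. ∎

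**Proposition 12.** *For this sequence, $\limsup_K\mathcal M(t_K)\ge\mathcal M(t_0)\,|\{g_{j_*}>0\}|$.*

*Proof.* We may assume that all $t_K>1/2$. Write $w_K=w_{t_K}$ and $E=\sup_Ke^{\Sigma(t_K)}$. Let $d$ be the largest power of $3$ dividing $q$.

**Step 1: a periodic factor.** Let $g$ be the density of $N^dU+qV$ on $\mathbb R/d\mathbb Z$, with respect to normalized Lebesgue measure. Its Fourier coefficients are
$$c_\theta=\widehat\mu(\theta N^d)\widehat\nu(q\theta),\qquad\theta\in d^{-1}\mathbb Z.$$

Write $N^dU=Z+U'$, where $Z$ is the integer formed by the first $d$ digits of $U$, and $U'\sim\mu$ is independent of $Z$. By (F3) and $N=3^a5^a$, the variable $Z$ takes every residue modulo $d$ with positive probability. Since
$$g(x)=d\sum_{n\in\mathbb Z}\mathbb P(Z\equiv n\bmod d)\,f_q(x-n),$$
we have $g\in L^2$. Moreover, $\{g>0\}$ has normalized measure $|\{g_{j_*}>0\}|$.

For $\theta\in d^{-1}\mathbb Z$, the numbers $\theta N^d$ and $q\theta$ are integers. Translation of the frequency by $\theta N^K$ therefore preserves the first $K-d$ factors of $\widehat\mu(\cdot)$ and the first $l$ factors of $\widehat\nu(t_K\,\cdot)$. Comparing the remaining factors gives
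$$\widehat f_{t_K}(\theta N^K+\zeta)=(c_\theta+o(1))\,\widehat f_{t_K}(\zeta)\qquad\text{as }\zeta/N^K\to0.\tag{13}$$

**Step 2: concentration of the Fourier transform.** Fix $R$, let $K$ be large, and put $r=K+R$. Lemma 5 gives $n\in[K-3R,K-R]$ with $S(r,n)\le C_1$. By (6) and (8), $m(I_r,n)\le1+\gamma_0\le2$.

The node $I_r$ has at most $N^{4R}$ descendants of level $n$. Apply (5) to each of them, measuring weight at the leaves and stopping at level $R$. By (9), the discarded leaves have total chain weight from $I_r$ at most $2E\eta(R)$. Again by (9), the sum of $\sup_Iw_K$ over the leaves outside $I_r$ is at most $E^2\eta(R)$.

Hence, outside a union of at most $N^{4R}$ intervals of length $N^{R+1}$, the integral of $w_K$ is at most $3NE^2\eta(R)$.

**Step 3: locating the large values.** Suppose $w_K(\xi_K)\ge c'>0$ along a subsequence. We claim that, along a further subsequence,
$$\xi_K=\theta N^K+O(1)\qquad\text{for some }\theta\in d^{-1}\mathbb Z.$$

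By (9) and (12), $\xi_K=O(N^K)$. Noncentral nodes have weight at most $\varepsilon$, so only boundedly many of them contain $\xi_K$. Thus $\xi_K$ is $O(1)$ plus a sum of boundedly many terms $mN^n$, with $|m|<N/2$ and $n\le K+O(1)$. Passing to a subsequence, we get
$$\xi_K=\theta N^K+\zeta_K,\qquad\theta\in\mathbb Z[1/15],\qquad\zeta_K=o(N^K).$$

For each fixed $i\ge0$, we have $t_K\xi_K/M^{l-i}\to q\theta M^i$. Therefore
$$\prod_{i\ge0}|\psi(q\theta M^i)|^2\ge c'.\tag{14}$$
By (F2), $\|q\theta M^{i+1}\|=M\|q\theta M^i\|$ for all large $i$. This forces $q\theta M^i\in\mathbb Z$ for large $i$. Hence $q\theta\in\mathbb Z[1/15]\cap\mathbb Z[1/10]=\mathbb Z[1/5]$.

If $q\theta\notin\mathbb Z$, the last noninteger in the sequence $(q\theta M^i)_{i\ge0}$ lies in $5^{-a}\mathbb Z\setminus\mathbb Z$. By (F3), this contradicts (14). So $q\theta\in\mathbb Z$. Since $5\nmid q$, it follows that $\theta\in d^{-1}\mathbb Z$.

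Now (13) gives $w_K(\zeta_K)\ge c'/2$ for large $K$. As $\zeta_K=o(N^K)$, estimates (9) and (12) force $\zeta_K$ to be bounded. This proves the claim.

**Step 4: the limit.** Pass to a diagonal subsequence such that, for every $R$, each interval in Step 2 satisfies one of two alternatives. Either the supremum of $w_K$ on it tends to zero, or it stays within bounded distance of $\theta N^K$ for some $\theta\in d^{-1}\mathbb Z$. Step 3 makes this possible. Then
$$\lim_{T\to\infty}\limsup_K\int_{\mathbb R\setminus W_{K,T}}w_K=0,\qquad W_{K,T}=\bigcup_{\theta\in d^{-1}\mathbb Z,\ |\theta|\le T}\big(\theta N^K+[-T,T]\big).$$

Put $g^{(T)}(x)=\sum_{|\theta|\le T}c_\theta e(\theta x)$ and $F_T=\widehat f_{t_0}\mathbf 1_{[-T,T]}$. By (13) and $t_K\to t_0$, for fixed $T$,
$$\widehat f_{t_K}\mathbf 1_{W_{K,T}}-\sum_{|\theta|\le T}c_\theta F_T(\cdot-\theta N^K)\longrightarrow0\quad\text{in }L^2.$$
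Distinct translates here are asymptotically orthogonal. So replacing $F_T$ by $\widehat f_{t_0}$ changes the sum by at most $\|g\|_2\|\widehat f_{t_0}-F_T\|_2+o(1)$ in norm. Plancherel's theorem gives
$$\lim_{T\to\infty}\limsup_K\big\|f_{t_K}-f_{t_0}\,g^{(T)}(N^K\cdot)\big\|_2=0.\tag{15}$$

Let $\Phi(u)=\min(1,\lambda|u|)$, where $\lambda>0$. Approximating $f_{t_0}$ by step functions shows that, for fixed $T$,
$$\int\Phi\big(f_{t_0}(z)g^{(T)}(N^Kz)\big)\,dz\longrightarrow\frac1d\int\!\!\int_0^d\Phi\big(f_{t_0}(z)g^{(T)}(x)\big)\,dx\,dz.$$
The densities $f_{t_K}$ and $f_{t_0}$ are supported in one bounded interval, and $\mathcal M(t_K)\ge\int\Phi(f_{t_K})$. Using (15) and letting $T\to\infty$, we obtain
$$\liminf_K\mathcal M(t_K)\ge\frac1d\int\!\!\int_0^d\Phi\big(f_{t_0}(z)g(x)\big)\,dx\,dz$$
along our subsequence. As $\lambda\to\infty$, the right side increases to $\mathcal M(t_0)|\{g_{j_*}>0\}|$, by Step 1. ∎

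## 7. Proofs of the theorems

*Proof of Theorem 1.* Fix a compact interval in $(1/2,\infty)$, a rational $t_0$ in its interior, and a number $m_0$ with $0<m_0<\mathcal M(t_0)$. Call a compact subinterval *admissible* if its interior contains a rational $t$ with $\mathcal M(t)>m_0$. The original interval is admissible.

**Claim.** For every $n\ge1$, each admissible interval $W$ contains two disjoint admissible intervals, of length at most $1/n$, such that $A+tB$ contains no closed interval of length $1/n$ for any $t$ in either of them.

Take a rational $t'$ in the interior of $W$ with $\mathcal M(t')>m_0$. By Lemma 10, choose $j_*$ with $\mathcal M(t')|\{g_{j_*}>0\}|>m_0$, and put $q=M^{j_*}-1$.

Proposition 12, applied at $t'$, gives parameters $t_K=qM^lN^{-K}$ in the interior of $W$, with $K$ arbitrarily large and $\mathcal M(t_K)>m_0$. They are distinct because $M$ and $N$ are multiplicatively independent. Moreover,
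$$N^K(A+t_KB)=N^KA+qM^lB\subset A+qB+\mathbb Z.$$
By (G2), $A+t_KB$ misses $N^{-K}(z_*+\mathbb Z)$. If $N^{-K}<1/n$, it therefore contains no closed interval of length $1/n$. By compactness, this property is open in $t$. Small neighbourhoods of two such parameters prove the claim.

Apply the claim successively for $n=1,2,\dots$. This produces a binary tree of nested admissible intervals, whose branches determine uncountably many distinct parameters $t$. For each of them, $A+tB$ has empty interior.

Each such $t$ is a limit of parameters $t_n$ with $|A+t_nB|>m_0$. Every open neighbourhood of the compact set $A+tB$ contains $A+t_nB$ for large $n$. Hence $|A+tB|\ge m_0$. Finally, $A+tB$ has no isolated points, because $A$ has none. It is therefore a Cantor set of positive measure.

For smaller parameters, use
$$A+tB=N^{-1}\big(\mathcal D_A+A+NtB\big).$$
If $A+NtB$ is a Cantor set of positive measure, then so is this finite union of copies of it. Iterating extends the conclusion to every open interval in $(0,\infty)$. ∎

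*Proof of Theorem 2.* For rational $t\ge1/2$, apply Corollary 6 and (9). Conditioning on the first digit of $U$ expresses the law of $U+tV$ as a finite mixture of affine images of the law of $U+NtV$. Iterating covers all rational $t>0$. ∎
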